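\documentclass{article}

\usepackage{amsmath, amssymb, amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\G{\mathbb{G}}
\def\E{\mathbb{E}}
\def\F{\mathcal{F}}
\def\cA{\mathcal{A}}
\def\cC{\mathcal{C}}
\def\cD{\mathcal{D}}
\def\cH{\mathcal{H}}
\def\a{\mathbf{a}}
\def\c{\mathbf{c}}
\def\ic{\mathbf{i}}
\DeclareMathOperator{\artanh}{artanh}

\title{Smoothness of fat baker attractors without transversality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
The SBR measure of the fat baker's transformation
\[
T(x,y)=(\ell x,\ \lambda y+\lfloor \ell x\rfloor)
\]
is the product of Lebesgue measure and a generalized Bernoulli convolution.
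For every $\ell\ge3$ and almost every $\lambda$, we prove that its density
lies in the Sobolev space $W^s$ whenever $\lambda^{1+2s}\ell>1$. This was
known only on intervals of transversality. The threshold is optimal below
an explicit value of $\lambda$, and the density is strictly smoother above
that value. For $\ell=2$ we obtain the threshold for $s\le1/2$, and we come
within one eighth of a derivative of it for all $s$. The method applies to
all homogeneous self-similar measures on the line.
\end{abstract}

\section{Introduction}

Let $\ell\ge2$ be an integer and $0<\lambda<1$. Our subject is the skew
product
\[
T:S^1\times\R\to S^1\times\R,\qquad T(x,y)=(\ell x,\lambda y+f(x)).
\]
For generic smooth $f$, Tsujii \cite{T} showed that the SBR measure is
absolutely continuous if $\lambda\ell>1$. Avila, Gou\"ezel and Tsujii
\cite{AGT} showed that its density is in $W^s$ if $\lambda^{1+2s}\ell>1$.
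Both proofs perturb $f$ in order to make the unstable curves transversal.

The model behind these results is the fat baker's transformation of
Alexander and Yorke \cite{AY}, taken here with $\ell$ branches:
$f(x)=\lfloor\ell x\rfloor$ for $0\le x<1$. Its SBR measure is
$\mathrm{Leb}\times\nu_\lambda$, where $\nu_\lambda$ is the law of
$\sum_{n\ge0}\omega_n\lambda^n$ and the digits $\omega_n$ are independent
and uniform in $\{0,\dots,\ell-1\}$. The only parameter is now $\lambda$.
The question of how smooth $\nu_\lambda$ is for almost every $\lambda$ goes
back to Erd\H{o}s \cite{E}; see the survey \cite{PSS}.

For $\ell=2$, Solomyak \cite{So} obtained an $L^2$ density for almost every
$\lambda>1/2$. Peres and Schlag \cite{PS} reached the threshold
$\lambda^{1+2s}\ell>1$ on intervals of transversality, where differences of
the power series have no double zero. For $\ell=2$ this covers
$\lambda<0.668$ \cite{SS1}. Elsewhere, the known results give an unspecified
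positive number of derivatives \cite{Sh1,SS2,Sh2}, or bounds obtained by
splitting the series into sparser ones \cite{E,So,PS}. The recent solution
of the exact overlaps conjecture \cite{KK1,O} and the recent work on
algebraic parameters \cite{CFMZ,KK2} concern dimension, integrability and
continuity. We prove the following in the whole parameter range.

\begin{theorem}\label{th:main1}
Let $\ell\ge3$. For almost every $\lambda\in(1/\ell,1)$ and every $s\ge0$
with $\lambda^{1+2s}\ell>1$, the SBR measure of the fat baker's
transformation has a density in $W^s(S^1\times\R)$. If $s\ge1$, the density
is also of class $C^s$.
\end{theorem}

To discuss optimality, put
\[
s(\lambda)=\sup\Bigl\{s\in\R\ ;\ \int|\hat\nu_\lambda(\xi)|^2(1+\xi^2)^s\,d\xi<\infty\Bigr\},
\qquad
\lambda_\ell=\ell\exp\Bigl(-2\sum_{n=2}^\ell\frac1n\Bigr).
\]
For $\ell\ge3$ we have $\ell^{-1}<\lambda_\ell<\ell^{-1/2}$, and a phase
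transition occurs at $\lambda_\ell$.

\begin{theorem}\label{th:main2}
Let $\ell\ge3$. Then $\lambda^{1+2s(\lambda)}\ell=1$ for almost every
$\lambda<\lambda_\ell$, and $\lambda^{1+2s(\lambda)}\ell<1$ for almost every
$\lambda>\lambda_\ell$.
\end{theorem}

For the classical Bernoulli convolutions we fall slightly short of the
threshold when $s>1/2$.

\begin{theorem}\label{th:two}
Let $\ell=2$. Then $2\lambda^{1+2s(\lambda)}=1$ for almost every
$\lambda<1/\sqrt2$. For almost every $\lambda$ and every $s\ge1/2$ with
\begin{equation}\label{eq:cos}
\lambda^2>\int_0^1|\cos\pi x|^{1/s}\,dx,
\end{equation}
the density is in $W^s$, and it is of class $C^s$ if $s\ge1$. Condition
\eqref{eq:cos} holds whenever $2\lambda^{1+2(s+1/8)}>1$.
\end{theorem}

For example, the density is $C^1$ for almost every $\lambda>0.798$, and
$C^2$ for almost every $\lambda>0.874$.

These theorems come from a general one. Let the digits $\omega_n$ take any
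distinct real values $f_1,\dots,f_\ell$ with any positive probabilities
$p_1,\dots,p_\ell$, and define $\nu_\lambda$ and $s(\lambda)$ as before.
For $q>0$, put
\[
\psi(q)=-\log\lim_{R\to\infty}\frac1R\int_0^R\Bigl|\sum_ip_ie^{2\pi\ic f_i\xi}\Bigr|^qd\xi,
\qquad \chi=\log\frac1\lambda,\qquad s_q=\frac{\psi(q)-\chi}{q\chi}.
\]
The function $\psi$ is continuous and increasing, with $\psi(0+)=0$ and
$\psi(2)=-\log\sum p_i^2$.

\begin{theorem}\label{th:main}
Fix the digits and their probabilities. For almost every $\lambda\in(0,1)$:
\begin{itemize}
\item[{\rm(1)}] if $\psi(q)\le2\chi$ and $s<s_q$, then
$(1+|\xi|)^s\hat\nu_\lambda(\xi)\in L^r(\R)$ for all $r\in[q,\infty]$;
\item[{\rm(2)}] $s(\lambda)\le\max_{0<q\le2}s_q$.
\end{itemize}
In particular, $s(\lambda)=\max_{0<q\le2}s_q$ for almost every $\lambda$ with
$\lambda^2\le\sum p_i^2$.
\end{theorem}

If $\psi(2)\le2\chi$ we may take $q=2$ in (1). Otherwise we may take the
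$q<2$ with $\psi(q)=2\chi$, for which $s_q=1/q$. This gives:

\begin{corollary}
For arbitrary digits and probabilities, for almost every $\lambda$ and every
$0\le s\le1/2$ with $\lambda^{1+2s}>\sum p_i^2$, the measure $\nu_\lambda$
has a density in $W^s(\R)$.
\end{corollary}

\begin{remark}
We expect equality in Theorem~\ref{th:main}(2) for almost every $\lambda$,
but we do not prove it in general. The transition in Theorem~\ref{th:main2}
occurs when the maximizing $q$ leaves the endpoint $2$. It resembles
freezing in Derrida's random energy model \cite{D}.
\end{remark}

We work on the frequency side, with the sequences $x\lambda^{-j}$ modulo
one. As in the Erd\H{o}s--Kahane argument \cite{E,Ka,PSS}, both $x$ and
$\lambda$ vary. The factor $2$ in the condition $\psi(q)\le2\chi$ counts
these two parameters. Transversality is replaced by Hochman's exponential
separation \cite{H}. Our main entropy inequality may be viewed as a Fourier
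dual of his theorem and of its extension to ergodic measures by Jordan and
Rapaport \cite{JR}, but we need it for a Jordan block. Deriving translation
invariance from positive entropy is a familiar theme of measure rigidity;
see for instance \cite{Ho}. The use of an extremal measure to get positive
entropy at most scales is taken from Shmerkin \cite{Sh2}. His theorem also
yields the case $k=1$ of Proposition~\ref{pp:local} for positive definite
trigonometric polynomials.

Section~\ref{sec:def} sets up the separation condition and a linear model
of the problem. The entropy inequality is proved in Section~\ref{sec:ent}.
Section~\ref{sec:prod} turns it into upper and lower bounds for products
along geometric progressions, and Section~\ref{sec:proofs} deduces the
theorems. The separation condition is checked in Section~\ref{sec:gene}.

\section{Some definitions}\label{sec:def}

We put $\theta=1/\lambda$, so that $\chi=\log\theta$. Shannon entropy,
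differential entropy and mutual information are denoted by $H$, $h$ and $I$.
Tori carry their Haar probability measure. We often use the Gibbs inequality
\[
h(Y)+\E\log\phi(Y)\le\log\int\phi
\]
and its discrete counterpart.

Let $\a=(a_1,\dots,a_d)$ be a $\Z$-basis of the group generated by the
digits, and write $f_i=\langle n_i,\a\rangle$ with $n_i\in\Z^d$. On
$\G=\R^d/\Z^d$, define $g(z)=|\sum_ip_ie^{2\pi\ic\langle n_i,z\rangle}|$.
Then
\begin{equation}\label{eq:fourier}
|\hat\nu_\lambda(x\theta^{N-1})|=|\hat\nu_\lambda(\lambda x)|\prod_{j=0}^{N-1}g(x\theta^j\a),
\end{equation}
and $e^{-\psi(q)}=\int_\G g^q$ by Weyl's equidistribution theorem.

We call a pair $(\theta,\a)$ {\em separated} if for every $\kappa$ there is
$C$ such that
\[
\Bigl|\sum_{j=0}^{M-1}\theta^j\langle P_j,\a\rangle\Bigr|\ge e^{-CM}
\]
for all $M\ge1$ and all $P_0,\dots,P_{M-1}\in\Z^d\cap[-\kappa,\kappa]^d$
that are not all zero. The next proposition is standard. Its proof is
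postponed to Section~\ref{sec:gene}.

\begin{proposition}\label{pp:gene}
{\rm(1)} The pair $(\theta,\a)$ is separated for almost every $\theta>1$.

{\rm(2)} There is $C$ such that, for $z\in\G$ and $0<r<1$, the set
$\{w\in[0,1]\ ;\ g(z+w\a)\le r\}$ is covered by $C$ intervals of length
$Cr^{1/C}$. In particular $\int g^{-t}<\infty$ for small $t>0$.
\end{proposition}

From here through Proposition~\ref{pp:local}, $(\theta,\a)$ is an arbitrary
separated pair and $k\in\{1,2\}$. Put
\[
A=\theta\quad(k=1),\qquad
A=\theta\begin{pmatrix}1&1\\0&1\end{pmatrix}\quad(k=2).
\]
For $w\in\R^k$, let $Lw$ be the sequence $L_jw=(A^jw)_1\,\a\in\G$, $j\ge0$.
When $k=2$ we have $L_jw=(w_1+jw_2)\theta^j\a$, which is the linearization
of $x\theta^j\a$ in $(x,\theta)$. When $k=1$, reading $Lw$ in blocks of
length $r$ amounts to replacing $(\theta,\a)$ by
$(\theta^r,(\a,\theta\a,\dots,\theta^{r-1}\a))$. This pair is again
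separated.

Let $|\cdot|$ be the sum norm on $\R^k$, and let $\gamma$ be the probability
density $\gamma(w)=2^{-k}e^{-|w|}$. It satisfies
\begin{equation}\label{eq:gamma}
\gamma(\cdot-w)\le e^{|w|}\gamma,\qquad \|\gamma(\cdot-w)-\gamma\|_{L^1}\le|w|.
\end{equation}
A {\em weight} is a strictly positive Lipschitz function $G$ on $\G$. For a
sequence $y=(y_j)$ in $\G$, put
\[
G_n(y)=\prod_{j=0}^{n-1}G(y_j),\qquad
Z_n(y)=\int_{\R^k}G_n(y+Lw)\gamma(w)\,dw,\qquad Z_n^*=\sup_yZ_n(y).
\]
Since $\sum_{j\ge0}\|A^{-j}\|<\infty$, we have the distortion bounds
\begin{equation}\label{eq:dist}
G_n(y+Lw)\le e^{C|A^nw|}G_n(y),\qquad Z_n(y+Lw)\le e^{|w|}Z_n(y).
\end{equation}

\begin{lemma}\label{lm:Z}
The following hold with constants independent of $n$, $n'$ and $y$.
\begin{itemize}
\item[{\rm(1)}] For each $R$, the sum of $G_n(y+LA^{-n}K)$ over the
$K\in\Z^k$ with $|A^{-n}K-b|\le R$ is at most $C(R)\theta^{kn}Z_n(y+Lb)$,
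for all $b\in\R^k$.
\item[{\rm(2)}] $Z^*_{n+n'}\le CZ_n^*Z_{n'}^*$. Hence
$\tau_k(G)=\lim\frac1n\log Z_n^*$ exists.
\item[{\rm(3)}] Let $U$ be a random point of a cube of side $2$ in $\R^k$,
and $K$ a random point of $\Z^k$ with $\|A^nU-K\|_\infty\le1$. Then
\[
H(K)+\E\log G_n(y+LU)\le kn\chi+\E\log Z_n(y+LU)+C.
\]
\end{itemize}
\end{lemma}

\begin{proof}
The cells $A^{-n}(K+[0,1)^k)$ have volume $\theta^{-kn}$. On each of them,
$\gamma(w)$ and $G_n(y+Lw)$ vary by a bounded factor. This gives (1). The
average over a cell of the last $n'$ factors of $G_{n+n'}(y+Lw)$ is at most
$CZ_{n'}^*$, which gives (2). For (3), replace $U$ by $A^{-n}K$ on the left
using \eqref{eq:dist}. Then apply the Gibbs inequality and (1), with $b$ any
value of $U$.
\end{proof}

A {\em filtered point of depth $N$} consists of a sequence $y$ in $\G$, a
random point $X\in[0,1]^k$ with bounded density, and finite
$\sigma$-algebras $\F_0\subset\dots\subset\F_N\subset\sigma(X)$ such that
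$A^tX$ stays in a unit cube on each atom of $\F_t$. We write $z=y+LX$ and
\[
F_N(G)=h(X)+\E\log G_N(z).
\]
An atom of $\F_t$ is {\em $c$-spread} if two independent samples $X',X''$ of
the law of $X$ conditioned on this atom satisfy
\[
\mathbb{P}\bigl(|(A^t(X'-X''))_k|\ge c\bigr)\ge c.
\]
Only the last coordinate is involved here. Let $\epsilon_t(c)$ be the total
probability of the atoms of $\F_t$ that are not $c$-spread. A sequence of
filtered points, one of each depth $N$, is {\em spread} if
\[
\lim_{c\to0}\ \limsup_{N\to\infty}\ \frac1N\sum_{t<N}\epsilon_t(c)=0.
\]

\section{Main entropy inequality}\label{sec:ent}

\begin{proposition}\label{pp:ent}
For every spread sequence of filtered points and every weight $G$,
\[
\limsup_{N\to\infty}\frac1NF_N(G)\le\log\int_\G G.
\]
\end{proposition}

Here is the idea. Take a long window of the sequence $z$, and smooth it
along the range of $L$ at larger and larger scales. By separation, it becomes
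uniform after a linear number of steps. On the other hand, resampling $X$
inside an atom translates the window without changing its law, and the
translation is almost independent of the window. So most smoothing steps
have almost no effect, and the window was nearly uniform after the first one.

\begin{proof}
We may assume $\int G=1$. Fix $\eta>0$. Constants $C$ depend only on
$\theta$, $\a$ and $G$. Constants $C'$ may also depend on $\eta$ and on the
choices made in Step 1. Neither kind depends on $M$, $N$ or $u$ below.

\medskip\noindent{\em Step 1. Choices.}
Let $V_j$ be independent random points of $\G$ whose density is a Fej\'er
kernel. We take its degree $\kappa$ so large that
$\E|\log G(\zeta+V_j)-\log G(\zeta)|\le\eta$ for all $\zeta\in\G$. By
separation, there is an integer $C_0\ge1$ such that, for all $M\ge1$ and
with $M'=C_0M$,
\begin{equation}\label{eq:sep}
\sum_{P\ne0}\Bigl|\sum_{j<M}\theta^{M'+j}\langle P_j,\a\rangle\Bigr|^{-2}\le1,
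\end{equation}
where $P$ runs over $(\Z^d\cap[-\kappa,\kappa]^d)^M$. Put $\eta'=\eta/C_0$.
Choose $c\in(0,1)$ with $\limsup_N\frac1N\sum_t\epsilon_t(c)<\eta'$, and
write $\epsilon_t=\epsilon_t(c)$.

Call $b\in\R^k$ {\em large} if $\|b\|_\infty\le2$ and $|b_k|\ge c/2$. Choose
an integer $n\ge1+8/c$ such that $v=A^{-n}b$ and $v'=A^{-2n}b'$ have norm at
most $\eta'$ for all large $b,b'$. If $k=2$, the ratios
$v_1/v_2=b_1/b_2-n$ and $v_1'/v_2'=b_1'/b_2'-2n$ differ by at least $1$. So
$|\det(v,v')|\ge\theta^{-3n}c^2/4$. For both values of $k$ we thus get a
constant $C_1$ with the following property:
\begin{itemize}
\item[($*$)] if $b,b'$ are large, every $w$ with $|w|\le1$ is within $\eta'$
of a combination of $A^{-n}b$ and $A^{-2n}b'$ with integer coefficients
bounded by $C_1$.
\end{itemize}
Finally, choose $m\ge1$ so large that $\varrho:=2k\sup_{i\ge m}\|A^{-i}\|$
satisfies $\varrho\le c/2$ and $C_1\varrho\le c\eta'$.

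Consider the filtered point of depth $N$. Choose $\F_t$-measurable points
$K_t=K_t(X)\in\Z^k$ with $\|A^tX-K_t\|_\infty\le1$. For each $i\le N-m$, let
$X^i$ be a new sample of the law of $X$ conditioned on the atom of $\F_i$
that contains $X$. These samples are taken independently given $X$. Put
\[
D_i=K_{i+m}(X^i)-K_{i+m}(X).
\]
This variable takes at most $C'$ values, and
\begin{equation}\label{eq:round}
|A^t(X^i-X)-A^{t-i-m}D_i|\le\varrho\qquad\text{for }t\le i.
\end{equation}
Let $\Gamma_t$ be random vectors with density $\gamma$. The $V_j$ and
$\Gamma_t$ are independent of each other and of $X$ and the $X^i$.

\medskip\noindent{\em Step 2. Smoothing a window.}
Fix $M$ and a time $u$ with $M'\le u\le N-M-m$. For $u-M'\le t\le u$, define
elements of $\G^M$ by
\[
Y=(z_{u+j}+V_{u+j})_{j<M},\qquad \Lambda_tw=(L_{u-t+j}w)_{j<M},\qquad
Y_t=Y+\sum_{i=t}^u\Lambda_i\Gamma_i.
\]
Moving $A^tX$ by $w$ moves $Y$ by $\Lambda_tw$, and
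$\Lambda_{t-1}=\Lambda_tA$.

Apply Lemma~\ref{lm:Z}(3) to $U=A^uX$ and $K=K_{u+M}$, conditionally on
$K_u$ and the $V_j$. By \eqref{eq:dist}, $\E\log Z_M(Y)\le\E\log Z_M(Y_u)+C$.
Since $\int Z_M=1$, the Gibbs inequality gives $\E\log Z_M(Y_u)\le-h(Y_u)$.
Hence
\begin{equation}\label{eq:window}
H(K_{u+M}\mid K_u)+\sum_{j<M}\E\log G(z_{u+j})-kM\chi\le-h(Y_u)+\eta M+C.
\end{equation}
Our task is to bound $-h(Y_u)$.

The Fourier coefficients of the law of $Y_{u-M'}$ vanish outside
$[-\kappa,\kappa]^{dM}$. Because of the summand
$\Lambda_{u-M'}\Gamma_{u-M'}$, those at $P\ne0$ are bounded by the terms of
\eqref{eq:sep}. So the density of $Y_{u-M'}$ is at most $2$, and
$h(Y_{u-M'})\ge-\log2$.

Fix $t>u-M'$. For a density $\phi$ on $\G^M$, write
$\phi^w=\phi(\cdot-\Lambda_tw)$ and $\delta(\phi,w)=\|\phi^w-\phi\|_{L^1}$.
This quantity is even and subadditive in $w$. From now on, $\phi$ is the
density of $Y_t$, and $\delta_t=\sup_{|w|\le1}\delta(\phi,w)$. By
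\eqref{eq:gamma}, $e^{-|w|}\phi\le\phi^w\le e^{|w|}\phi$. Therefore
\[
\int\phi^w\log\frac{\phi^w}\phi\le\int(\phi^w-\phi)\log\frac{\phi^w}\phi
\le|w|\,\delta(\phi,w)\le|w|(1+|w|)\delta_t.
\]
Since $Y_{t-1}=Y_t+\Lambda_tA\Gamma_{t-1}$, it follows that
$h(Y_{t-1})\le-\E\log\phi(Y_{t-1})\le h(Y_t)+C\delta_t$. Summing over $t$,
we get
\begin{equation}\label{eq:tele}
-h(Y_u)\le\log2+C\sum_{u-M'<t\le u}\delta_t.
\end{equation}

\medskip\noindent{\em Step 3. Almost invariance.}
Let $u-M'<t<u-2n$ and $i\in\{t+n,t+2n\}$. Put
$\cC=(D_j)_{u-M'\le j\le t-m}$. The conditional law of $\cC$ given $X$
depends only on the atom of $\F_t$. Thus $\cC$, $X$ and $X^i$ are independent
given $\F_i$. In particular, exchanging $X$ and $X^i$ preserves the law of
$(\cC,X,X^i)$.

Let $\phi_\c$ be the density of $Y_t$ given $\cC=\c$, and $\phi_{\c,D}$ its
density given also $D_i=D$. The exchange turns $D_i$ into $-D_i$ and $Y_t$
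into $Y_t+\Lambda_tA^t(X^i-X)$. So $D$ and $-D$ are equally likely given
$\c$. Using \eqref{eq:round}, \eqref{eq:gamma} and the summand
$\Lambda_t\Gamma_t$ of $Y_t$, we also get
\[
\|(\phi_{\c,D})^{v}-\phi_{\c,-D}\|_{L^1}\le\varrho,\qquad\text{where }v=A^{t-i-m}D.
\]
Put $I_{t,i}=I(D_i;Y\mid\cC)$, which is at least $I(D_i;Y_t\mid\cC)$. By
Pinsker's inequality,
$\E\|\phi_{\cC,D_i}-\phi_\cC\|_{L^1}\le\sqrt{2I_{t,i}}$. Hence
\begin{equation}\label{eq:inv}
\E\,\delta(\phi_\cC,A^{t-i-m}D_i)\le\varrho+2\sqrt{2I_{t,i}}.
\end{equation}

Call $\c$ {\em good for $i$} if, given $\cC=\c$, the $c$-spread atoms of
$\F_i$ have probability at least $1/2$. The other values of $\cC$ have total
probability at most $2\epsilon_i$. Given a good $\c$, the vector $A^{-m}D_i$
is large with probability at least $c/2$. This follows from \eqref{eq:round}
with $t=i$ and from the conditional independence above. Among the large
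values $b$ that this vector takes, let $b_i(\c)$ minimize
$\delta(\phi_\c,A^{t-i}b)$. By \eqref{eq:inv},
\[
\E\bigl[\delta(\phi_\cC,A^{t-i}b_i(\cC))\,;\ \cC\text{ good for }i\bigr]
\le\frac2c\bigl(\varrho+2\sqrt{2I_{t,i}}\bigr).
\]
We have $\delta(\phi_\c,w)\le|w|$ by \eqref{eq:gamma}, and
$\delta(\phi,w)\le\E\,\delta(\phi_\cC,w)$. Applying ($*$) when $\c$ is good
for both values of $i$, we obtain
\begin{equation}\label{eq:delta}
\delta_t\le5\eta'+\sum_{i\in\{t+n,t+2n\}}\bigl(2\epsilon_i+C'\sqrt{I_{t,i}}\bigr).
\end{equation}

Put $J(r)=I((D_j)_{u-M'\le j\le r};Y)$ and $J_u=J(u-1)$. The function $J$ is
nondecreasing, and the chain rule gives $I_{t,i}\le J(t+2n)-J(t-m)$. So the
sum of all the $I_{t,i}$ is at most $2(2n+m)J_u$. We combine
\eqref{eq:tele} and \eqref{eq:delta} with the Cauchy--Schwarz inequality,
and use $\delta_t\le1$ for $t\ge u-2n$. The result is
\begin{equation}\label{eq:hY}
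-h(Y_u)\le C\eta M+C\sum_{u-M'\le i<u}\epsilon_i+C'+C'\sqrt{MJ_u}.
\end{equation}

\medskip\noindent{\em Step 4. Averaging over the window.}
For an interval $B$ of times, let $\cH(B)$ be the entropy of
$(D_j,z_j+V_j)_{j\in B}$ with respect to the product of counting and Haar
measures. It is subadditive, and $|\cH(B)|\le C'\#B$ thanks to the noise
$V_j$. Moreover,
\[
J_u\le\cH([u-M',u))+\cH([u,u+M))-\cH([u-M',u+M)).
\]
Pass to a subsequence of $N$ that realizes $\limsup F_N(G)/N$ and along which
\[
\cH_r=\lim_N\frac1N\sum_{t\le N-m-r}\cH([t,t+r))
\]
exists for every $r$. The sequence $\cH_r$ is subadditive, so $\cH_r/r$ has a
finite limit. Hence $\cH_{M'}+\cH_M-\cH_{M'+M}=o(M)$ as $M\to\infty$. This
expression bounds the upper limit in $N$ of $\frac1N\sum_uJ_u$.

Now $h(X)\le H(K_N)-kN\chi+C$. Applying the chain rule along each residue
class modulo $M$ and averaging, we get
\[
H(K_N)\le\frac1M\sum_uH(K_{u+M}\mid K_u)+O(1)\qquad\text{as }N\to\infty.
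\]
Averaging \eqref{eq:window} and \eqref{eq:hY} over $u$ therefore gives
\[
\limsup_{N\to\infty}\frac{F_N(G)}N\le C\eta+\frac{C'}M
+C'\sqrt{\frac{\cH_{M'}+\cH_M-\cH_{M'+M}}M}.
\]
Let $M\to\infty$, and then $\eta\to0$.
\end{proof}

\section{Products along geometric progressions}\label{sec:prod}

\begin{proposition}\label{pp:local}
If a weight $G$ satisfies $\int G\le1$ and $\max G\le\theta^k$, then
$\tau_k(G)\le0$.
\end{proposition}

\begin{proof}
We treat $k=1$ first and then $k=2$, by the same argument. Suppose that
$\tau=\tau_k(G)>0$. For each $N$, choose $y$ with
$\int_{[0,1)^k}G_N(y+Lw)\,dw\ge Z_N^*/C$. Let $X$ have density proportional
to $G_N(y+Lw)$ on $[0,1)^k$. Put $K_t=\lfloor A^tX\rfloor$ and
$\F_t=\sigma(K_0,\dots,K_t)$. Then $F_N(G)\ge\tau N-o(N)$. We will show that
this sequence of filtered points is spread, which contradicts
Proposition~\ref{pp:ent}.

Fix a large $m$. For an atom $\cA$ of $\F_t$, where $t\le N-m$, put
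\[
\Phi(\cA)=H(\F_{t+m}\mid\cA)+\sum_{j<m}\E[\log G(z_{t+j})\mid\cA]-km\chi.
\]
By the chain rule, the mean of $\Phi$ over $t$ and $\cA$ is at least
$\tau m-o(1)$ as $N\to\infty$.

Given $K_{t+m}$, the tuple $(K_{t+1},\dots,K_{t+m})$ takes at most $Cm^2$
values with positive probability. Indeed, the image of a unit cube under
$A^{-j}$ meets a bounded number of grid hyperplanes, and $O(m)$ hyperplanes
cut $\R^k$ into $O(m^2)$ regions. So we may replace $\F_{t+m}$ by
$K=K_{t+m}$ in $\Phi$, with an error $O(\log m)$. Uniformly in $N$, $t$ and
$\cA$, we then have
\begin{equation}\label{eq:Phi}
\Phi(\cA)\le\tau m+o(m),\qquad \Phi(\cA)\le H(K^*\mid\cA)+o(m),
\end{equation}
where $K^*$ is the last coordinate of $K$.

The first bound is Lemma~\ref{lm:Z}(3). For $k=1$, the second follows from
$G\le\theta$. For $k=2$, replace $A^tX$ by $A^{-m}K$ using \eqref{eq:dist},
and condition on $K^*$. The point $A^{-m}K$ then moves on a horizontal line.
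Its first coordinate $U$ lies in an interval of length $2$, and $\theta^mU$
is an integer that determines $K$. Lemma~\ref{lm:Z}(3) in dimension one gives
\[
\Phi(\cA)\le H(K^*\mid\cA)+m\tau_1(G)-m\chi+o(m).
\]
Finally $\tau_1(G)-\chi=\tau_1(G/\theta)\le0$ by the case $k=1$. This proves
\eqref{eq:Phi}.

By the first bound in \eqref{eq:Phi} and Markov's inequality, the mean over
$t$ of the probability that $\Phi<\tau m/2$ tends to $0$ as $N\to\infty$ and
then $m\to\infty$. On every other atom, $H(K^*\mid\cA)\ge\tau m/3$. Now $K^*$
takes at most $\theta^m+2$ values on $\cA$. If three consecutive values
carried mass at least $1-c$, its entropy would be at most
$\log6+c\log(\theta^m+2)$. This is impossible for $c\le\tau/(4\chi)$ and
large $m$. So two independent samples of $K^*$ differ by at least $2$ with
probability at least $c$. The atom is therefore $\theta^{-m}$-spread for
large $m$, as required.
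\end{proof}

We return to the vector $\a$ attached to the digits, and let $\theta$ vary.

\begin{proposition}\label{pp:upper}
Let $G$ be a weight with $\int G\le1$. For almost every $\theta>1$ with
$\theta^2\ge\max G$,
\[
\limsup_{N\to\infty}\frac1N\log\int_1^\theta\prod_{j<N}G(x\theta^j\a)\,dx\le0.
\]
\end{proposition}

\begin{proof}
Fix $\eta>0$ and $\theta_0$ such that $(\theta_0,\a)$ is separated and
$\theta_0^2\ge\max G$. We use the linear model with $k=2$ at $\theta_0$. On
the convex cone $\Sigma=\{w_1>0,\ |w_2|\le\delta w_1\}$, consider the
diffeomorphism $\Theta(w)=\theta_0e^{w_2/w_1}w$. If
$w=(x,x\log(\theta/\theta_0))$, then $(\Theta^jw)_1=x\theta^j$.

The derivative $D\Theta^j(w)$ depends only on $w_2/w_1$, and equals $A^j$
when $w_2=0$. Given $M$, we can therefore choose $\delta$ so small that
$\det D\Theta^M\ge\theta_0^{2M}/2$ on $\Sigma$ and
\[
|\Theta^jw-\Theta^jw'-A^j(w-w')|\le1/M
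\]
for $j\le M$ and $w,w'\in\Sigma$ with $|w-w'|\le2$. Put
\[
W_N=\sup_Q\int_{Q\cap\Sigma}\prod_{j<N}G((\Theta^jw)_1\a)\,dw,
\]
where $Q$ runs over the squares of the integer grid.

Fix $Q$ and $w'\in Q\cap\Sigma$, and put $y_j=(\Theta^jw')_1\a$. Cut
$Q\cap\Sigma$ according to the value of
$K=\lfloor\Theta^Mw\rfloor-\lfloor\Theta^Mw'\rfloor$. On each piece,
$|A^M(w-w')-K|\le C$. So $|A^{-M}K|\le C$, and the product of the first $M$
factors is at most $CG_M(y+LA^{-M}K)$. The integral of the next $N$ factors
over the piece is at most $2\theta_0^{-2M}W_N$. By Lemma~\ref{lm:Z}(1),
\[
W_{N+M}\le CZ_M^*W_N,
\]
with $C$ independent of $M$. By Proposition~\ref{pp:local}, we can take $M$
with $CZ_M^*\le e^{\eta M}$. Then $W_N=O(e^{\eta N})$. Changing variables, we
find a neighborhood $\mathcal U$ of $\theta_0$ with
\[
\int_{\mathcal U}\int_1^\theta\prod_{j<N}G(x\theta^j\a)\,dx\,d\theta=O(e^{\eta N}).
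\]
By the Borel--Cantelli lemma, the upper limit in the statement is at most
$2\eta$ for almost every $\theta\in\mathcal U$. Countably many such
neighborhoods cover all the admissible $\theta_0$. We conclude by
Proposition~\ref{pp:gene}(1), letting $\eta\to0$ along a sequence.
\end{proof}

The lower bound needs no averaging over $\theta$. Here $k=1$.

\begin{proposition}\label{pp:lower}
Let $(\theta,\a)$ be separated, and let $\rho$ be a weight with $\int\rho=1$
and $\int\rho\log\rho<\chi$. Then, for every sequence $y$,
\[
\limsup_{N\to\infty}\frac1N\log\int_0^1g_N(y+Lw)^2\,dw\ge\int\rho\log\frac{g^2}\rho.
\]
\end{proposition}

\begin{proof}
For an integer $M$, put $R=C_2M$ and define, for $\zeta\in\G^M$,
\[
S(\zeta)=\int_\R e^{-R|w|}\rho_M(\zeta+Lw)\,dw.
\]
The constant $C_2=C_2(\rho)\ge1$ is taken so large that the range
$|w|\le1/4$ always carries at least half of this integral. Note that
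$S(\zeta+Lw)\le e^{R|w|}S(\zeta)$. Fix $\eta>0$.

\medskip\noindent{\em Step 1.} We claim that there are $t\in(0,1)$ and
arbitrarily large $M$ with
\begin{equation}\label{eq:neg}
\log\int\rho_MS^{-1-t}\le t\eta M.
\end{equation}
Changing one coordinate of $\zeta$ changes $\log S$ by at most
$C_3=\log(\max\rho/\min\rho)$. The bounded differences inequality \cite{M}
then gives
\[
\int\exp\Bigl(\pm t\Bigl(\log S-\int\log S\Bigr)\Bigr)\le e^{C_3^2t^2M/8},
\qquad\text{so}\qquad \int S^{-t}\int S^t\le e^{C_3^2t^2M/4}.
\]
By the law of large numbers, the weight $\min(\rho_r,\theta^r)$ on $\G^r$ has
integral in $[1/2,1]$ for large $r$. Let $M$ be a multiple of $r$. Define
$S'\le S$ like $S$, using this weight on each block of length $r$. Then
$\int S'\ge2^{-M/r}/R$. Also $\sup S'\le e^{o(M)}$, by
Proposition~\ref{pp:local} for blocks of length $r$. Thus
$\int S^t\ge\int(S')^t\ge2^{-M/r}e^{-o(M)}$.

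Translating by $Lw$ and averaging over $0\le w\le1/R$, we get
$\int\rho_MS^{-1-t}\le e^3R\int S^{-t}$. So the left side of \eqref{eq:neg}
is at most $(C_3^2t^2/4+1/r)M$ for large $M$. The claim follows by taking $t$
small and then $r$ large.

\medskip\noindent{\em Step 2.} Take such an $M$, with
$\beta=\theta^M\ge\max(4,R)$. Let $\zeta_i(x)\in\G^M$, $i\ge0$, be the
successive blocks of length $M$ in $y+Lx$. We choose random digits
$b_i\in\{0,\dots,\lfloor\beta\rfloor-1\}$ one after another, and put
$x_i=\sum_{l<i}b_l\beta^{-l-1}$. Given the earlier digits, the probability of
$b_i=b$ is proportional to
\[
e^{-R|b/\beta-1/2|}\rho_M\bigl(\zeta_i(x_i)+L(b/\beta)\bigr).
\]
Let $X$ be uniform in $[x_n,x_n+\beta^{-n})$. These intervals are disjoint
for distinct digit strings. With $\F_i=\sigma(b_0,\dots,b_{i-1})$, we get a
filtered point of depth $n$ for blocks of length $M$. The conditional
probability of every digit is bounded below independently of $i$ and $n$. So
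the sequence of these filtered points is spread.

By \eqref{eq:dist} and the choice of $C_2$, the normalizing sum for $b_i$ is
at least
\[
C^{-1}\beta S\bigl(\zeta_i(x_i)+L(1/2)\bigr)
\ge C^{-1}\beta e^{-R|b_i/\beta-1/2|}S(\zeta_i(x_{i+1})),
\]
where $C$ is independent of $M$. Replacing $x_{i+1}$ by $X$ changes $\rho_M$
and $S$ by bounded factors. So the density of $X$, at the point $X$, is at
most $C^n\prod_{i<n}(\rho_M/S)(\zeta_i(X))$. This gives
$F_n(\rho_M/S)\ge-Cn$. Now
\[
tF_n(\rho_M)=(1+t)F_n(\rho_M/S)-F_n(\rho_MS^{-1-t}).
\]
Put $N=nM$, with $M$ fixed and large enough. By Proposition~\ref{pp:ent} and
\eqref{eq:neg}, we get $F_n(\rho_M)\ge-2\eta N$ for large $n$.

Let $\tilde g=\max(g,\epsilon)$ and $0<t'<1$. In the same way,
\begin{align*}
t'F_n(\tilde g_M^2)&=(1+t')F_n(\rho_M)-F_n(\rho_M^{1+t'}\tilde g_M^{-2t'})\\
&\ge-4\eta N-N\log\int\rho^{1+t'}g^{-2t'}-o(N).
\end{align*}

\medskip\noindent{\em Step 3.} It remains to remove $\epsilon$. The
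conditional probabilities of the digits are bounded away from $1$. So, given
$\F_i$, the point $\beta^i(X-x_i)$ lies in any interval of length $r$ with
probability at most $C'r^{1/C'}$. Here $C'$ depends on $M$, but not on $i$ or
$n$. By Proposition~\ref{pp:gene}(2), after enlarging $C'$,
\[
\mathbb P\bigl(g(y_j+L_jX)\le r\bigr)\le C'r^{1/C'}\qquad\text{for all }j<N.
\]
Hence $(F_n(\tilde g_M^2)-F_n(g_M^2))/N\to0$ as $\epsilon\to0$, uniformly in
$n$. By the Gibbs inequality, $F_n(g_M^2)\le\log\int_0^1g_N(y+Lw)^2\,dw$. So
the upper limit in the statement is at least
\[
-\frac{4\eta}{t'}-\frac1{t'}\log\int\rho\,(\rho/g^2)^{t'}.
\]
Let $\eta\to0$, and then $t'\to0$.
\end{proof}

\section{Proof of the main theorems}\label{sec:proofs}

Put $\cD(q)=\psi(q)-q\psi'(q)$. For the probability density
$\rho=e^{\psi(q)}g^q$ we have
\[
\int\rho\log\rho=\cD(q),\qquad\int\rho\log g=-\psi'(q).
\]
As $\psi$ is strictly concave, $\cD$ increases strictly from $\cD(0+)=0$.
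Also $\partial s_q/\partial q=(\chi-\cD(q))/(q^2\chi)$. So $s_q$ has a unique
maximum point $q_*$ in $(0,2]$. If $\cD(2)\le\chi$, then $q_*=2$. Otherwise
$q_*<2$ and $\cD(q_*)=\chi$.

\begin{proof}[Proof of Theorem~\ref{th:main}]
(1) Decreasing $q$ slightly, we may assume that it is rational. For rational
$\epsilon\in(0,1)$, put $\tilde g=\max(g,\epsilon)$ and
$G=\tilde g^q/\int\tilde g^q$. Then $\max G\le e^{\psi(q)}\le\theta^2$. For
almost every $\theta$, Proposition~\ref{pp:upper} applies to all these
countably many weights.

Cut $[1,\theta]$ into intervals $B$ of length between $\theta^{-N}$ and
$2\theta^{-N}$. Let $\Pi_B$ be the supremum of
$\prod_{j<N}\tilde g(x\theta^j\a)$ on $B$. Take $s<s'<s_q$. Since
$\theta\int g^q=\theta^{-qs_q}$, the distortion bound \eqref{eq:dist} gives
\[
\sum_B\Pi_B^q\le e^{o(N)}\Bigl(\theta\int\tilde g^q\Bigr)^N\le\theta^{-qs'N}
\]
for small $\epsilon$ and large $N$. Hence
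$(\sum_B\Pi_B^r)^{1/r}\le\theta^{-s'N}$ for all $r\ge q$. By
\eqref{eq:fourier}, the $L^r$ norm of $\hat\nu_\lambda$ on
$[\theta^{N-1},\theta^N]$ is $O(\theta^{-s'N})$. This proves (1).

(2) Let $(\theta,\a)$ be separated. Rescaling the digits and $\a$ affects
neither separation nor $g$ nor $s(\lambda)$. So we may assume
$|\hat\nu_\lambda|\ge1/2$ on $[0,2]$. If $s<s(\lambda)$, then
\eqref{eq:fourier} gives
\[
\int_1^2\prod_{j<N}g(x\theta^j\a)^2\,dx=O(\theta^{-(1+2s)N}).
\]
Let $q<q_*$, so that $\cD(q)<\chi$. Apply Proposition~\ref{pp:lower} with
$y_j=\theta^j\a$ and $\rho=\tilde g^q/\int\tilde g^q$, and let
$\epsilon\to0$. We obtain $(1+2s)\chi\le\cD(q)+2\psi'(q)$. As $q\to q_*$, the
right side tends to $(1+2s_{q_*})\chi$, whether $q_*=2$ or $\cD(q_*)=\chi$.
\end{proof}

For the rest of this section the digits are uniform in $\{0,\dots,\ell-1\}$.
Then $\ell g=|1-\zeta^\ell|/|1-\zeta|$ with $\zeta=e^{2\pi\ic x}$, and
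$\psi(2)=\log\ell$. We have
\[
\log(\ell g)=\sum_{n\ge1}\frac{\cos2\pi nx-\cos2\pi\ell nx}n,\qquad
\ell g^2=\sum_{|n|<\ell}\Bigl(1-\frac{|n|}\ell\Bigr)\zeta^n.
\]
Parseval's identity gives
\begin{equation}\label{eq:D2}
\cD(2)=2\sum_{n=2}^\ell\frac1n-\log\ell=-\log\lambda_\ell.
\end{equation}
This is less than $\log\ell$. For $\ell\ge3$ it exceeds $\frac12\log\ell$, by
induction: $\frac56>\frac34\log3$ and
$\frac1{\ell+1}\ge\frac34\log(1+\frac1\ell)$. For $\ell=2$ it is less than
$\frac12\log2$.

\begin{lemma}\label{lm:dir}
If $\ell\ge3$ and $0<q<2$, then $\psi(q)>\dfrac{2q}{2+q}\log\ell$.
\end{lemma}

\begin{proof}
{\em The case $\ell=3$.} Put $b=\log3$. For $q>-1$, the function
\[
\Delta(q)=\int g^q-\exp\Bigl(-\frac{2qb}{2+q}\Bigr)
\]
is the Laplace transform of $\mu_1-\mu_2$. Here $\mu_1$ is the law of
$-\log g$, and
\[
\mu_2=e^{-2b}\Bigl(\delta_0+e^{-2x}\sum_{n\ge1}\frac{(4b)^nx^{n-1}}{n!\,(n-1)!}\,dx\Bigr)
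\qquad\text{on }[0,\infty).
\]
The series equals $4b\prod_i(1+16bx/j_i^2)$, where the $j_i$ are the positive
zeros of the Bessel function $J_1$. So the density of $\mu_2$ on
$(0,\infty)$ is log-concave.

Put $y=3e^{-x}$ and $\varphi(y)=((3-y)(1+y))^{-1/2}$. The density of $\mu_1$
at $x$ is $y\varphi(y)/\pi$ for $1<y<3$, and
$y(\varphi(y)+\varphi(-y))/\pi$ for $0<y<1$. It is log-convex in $x$ on each
of these two ranges. On the first,
\[
2\frac{d^2}{dx^2}\log\varphi(y)=\frac{3y}{(3-y)^2}-\frac y{(1+y)^2}>0.
\]
On the second, it is a power series in $y$ with nonnegative coefficients.
Indeed, $\sqrt3\,\varphi(y)$ is the mean of $1/(1-ay)$ when $a$ has the
arcsine law on $[-1,1/3]$.

Thus $\mu_1-\mu_2$ is negative only at $0$ and on at most two intervals. It
has at most five changes of sign. By Descartes' rule of signs for Laplace
transforms \cite[Part V, Chapter 1]{PSz}, the number of zeros of $\Delta$ in
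$(-1,\infty)$, counted with multiplicity, is at most the number of these
changes.

We now locate five zeros. The Fourier series above shows that $-\log g$ has
mean $b$ and variance $\pi^2/9$. The measure $\mu_2$ has mean $b$ and variance
$b$, and $\pi^2/9<1.097<b$. So $\Delta$ has a double zero at $0$ and is
negative nearby. Next, $\Delta(2)=0$. The inequality $\cD(2)>b/2$ means
$\psi'(2)<b/4$, so $\Delta'(2)>0$. Finally, $\Delta\to+\infty$ as $q\to-1$,
and $\Delta\to-1/9$ as $q\to\infty$. This gives one zero in $(-1,0)$ and one
in $(2,\infty)$. No zero is left for $(0,2)$, and so $\Delta<0$ there.

\medskip\noindent{\em The case $\ell>3$.} Put $\sigma=q^2/(2+q)$ and
$R_\ell=\int(\ell g)^q$. We know that $R_3<3^\sigma$, and we want
$R_\ell<\ell^\sigma$. For $r>-1$, the $n$-th Fourier coefficient of
$|1-\zeta|^r$ is
\[
c(r)\prod_{j=0}^{|n|-1}\frac{j-r/2}{j+1+r/2},\qquad\text{where }
c(r)=\frac{\Gamma(1+r)}{\Gamma(1+r/2)^2}.
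\]
For $r=q$ and $n\ne0$ these coefficients are negative, and the function
vanishes at $\zeta=1$. So
$|1-\zeta|^q=c(q)\sum_{n\ge1}\pi_n(1-\mathrm{Re}\,\zeta^n)$ for some
probability vector $(\pi_n)$. Moreover,
\[
\int\frac{1-\mathrm{Re}\,\zeta^n}{|1-\zeta|^q}=c(-q)(1-r_n),\qquad\text{where }
r_n=\prod_{j=0}^{n-1}\frac{j+q/2}{j+1-q/2}.
\]
This holds for $q<1$, and for $1<q<2$ by analytic continuation. For $q\ne1$
we thus have
\[
R_\ell=\alpha-\sum_{n\ge1}\pi_n\alpha r_{n\ell},\qquad\text{where }
\alpha=c(q)c(-q)=\frac{\tan(\pi q/2)}{\pi q/2}.
\]
With $x=1/(2n+1)$,
\[
\log\frac{r_{n+1}(n+1)^{1-q}}{r_nn^{1-q}}=2(1-q)\artanh x-2\artanh((1-q)x).
\]
By convexity this has the sign of $1-q$, which is the sign of $\alpha$. So
$\alpha r_nn^{1-q}$ increases with $n$, and $(R_\ell-\alpha)\ell^{1-q}$
decreases with $\ell$. Writing $\alpha'=(1-q)\alpha$, we get
\begin{align*}
R_\ell&\le R_3(\ell/3)^{q-1}+\alpha'\int_1^{\ell/3}x^{q-2}\,dx\\
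&<3^\sigma+\bigl((q-1)3^\sigma+\alpha'\bigr)\int_1^{\ell/3}x^{q-2}\,dx.
\end{align*}
The first inequality extends to $q=1$ by continuity, and then so does the
second. On the other hand,
$\ell^\sigma=3^\sigma+\sigma3^\sigma\int_1^{\ell/3}x^{\sigma-1}\,dx$ and
$\sigma-(q-1)=\frac{2-q}{2+q}>0$. So it suffices to prove
$\frac{2+q}{2-q}\alpha'\le3^\sigma$. Euler's products give
\[
\alpha'=(1-q)\prod_{n\ge1}\frac{1-q^2/(2n)^2}{1-q^2/(2n-1)^2}
\le\frac{1-q^2/4}{(1+q)(1-q^2/9)}.
\]
Therefore
\[
\log\Bigl(\frac{2+q}{2-q}\alpha'\Bigr)\le\frac{q^2}{4(1+q)}+\frac{q^2}4\log\frac95
\le\sigma\Bigl(\frac12+\log\frac95\Bigr)<\sigma\log3.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorems~\ref{th:main1} and~\ref{th:main2}]
The condition $\lambda^{1+2s}\ell>1$ means $s<s_2$. Let $\lambda$ satisfy the
conclusions of Theorem~\ref{th:main}.

If $\lambda\le\ell^{-1/2}$, then $s(\lambda)=s_{q_*}\ge s_2$. By
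\eqref{eq:D2}, equality holds exactly when $\lambda\le\lambda_\ell$.

If $\lambda>\ell^{-1/2}$, take $q<2$ with $\psi(q)=2\chi$.
Lemma~\ref{lm:dir} gives $(1+2/q)\chi>\log\ell$. Hence
$s(\lambda)\ge s_q=1/q>s_2$.

Finally, suppose $1\le s<s_2$. Then we are in the second case, and $q<1$. So
$(1+|\xi|)^s\hat\nu_\lambda\in L^1$, and the density is of class $C^s$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:two}]
If $\lambda<1/\sqrt2$, then $\cD(2)<\frac12\log2<\chi$. So $q_*=2$, and
$s(\lambda)=s_2$ almost everywhere. Condition \eqref{eq:cos} means
$\psi(1/s)>2\chi$. Under this condition, Theorem~\ref{th:main}(1) applies
with the $q<1/s$ for which $\psi(q)=2\chi$, and gives the stated regularity.

For the last assertion we need $\psi(q)\ge8q\log2/(8+5q)$ for $0<q\le2$. We
have
\[
q\log2-\psi(q)=\log c(q)=\sum_{n\ge1}\log\Bigl(1+\frac{q^2/4}{n(n+q)}\Bigr).
\]
So it suffices to show that $\sum_{n\ge1}\frac{8+5q}{n(n+q)}\le20\log2$. The
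first term is convex in $q$. The sum of the others is concave. At $q=1$ it
has value $13/2$ and slope $\frac52-13(\frac74-\frac{\pi^2}6)\in(1.1,1.2)$.
Replace this sum by its tangent at $q=1$, and evaluate the resulting convex
function at $q=0$ and $q=2$. This gives the bound $13.7<20\log2$.
\end{proof}

\section{Genericity of the separation condition}\label{sec:gene}

It remains to prove Proposition~\ref{pp:gene}. The argument is the one used
in \cite{H} for analytic families.

\begin{lemma}\label{lm:sub}
Let $\mathcal K$ be a compact family of holomorphic functions on a connected
open set that contains a compact interval $B$, and assume
$0\notin\mathcal K$. There is $C$ such that, for $\varphi\in\mathcal K$ and
$0<r<1$, the set $\{x\in B\ ;\ |\varphi(x)|\le r\}$ is covered by $C$
intervals of length $Cr^{1/C}$.
\end{lemma}

\begin{proof}
Given $\varphi_0\in\mathcal K$ and $x_0\in B$, take a small disc around $x_0$
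on whose boundary $\varphi_0$ does not vanish. Every $\varphi$ close to
$\varphi_0$ has the same number of zeros $x_1,\dots,x_n$ in the disc. By the
minimum modulus principle, $|\varphi(x)|\ge c\prod_i|x-x_i|$ there, with $c>0$
independent of $\varphi$. This proves the claim near $(\varphi_0,x_0)$, and
compactness does the rest.
\end{proof}

For Proposition~\ref{pp:gene}(2), apply the lemma to the functions
\[
w\mapsto\sum_ip_ie^{2\pi\ic(\langle n_i,z\rangle+f_iw)},\qquad z\in\G.
\]
None of them vanishes identically, because the $f_i$ are distinct. The
integrability of $g^{-t}$ then follows from Fubini's theorem.

For Proposition~\ref{pp:gene}(1), fix an integer $\kappa$ and a compact
interval $B\subset(0,1)$. Let $\mathcal K$ be the family of power series on
the unit disc with nonzero constant term and with coefficients in the finite
set $\{\langle P,\a\rangle\ ;\ P\in\Z^d\cap[-\kappa,\kappa]^d\}$. The
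coordinates of $\a$ are rationally independent. So each sum in the definition
of separation has the form $\theta^n\varphi(\lambda)$, with $n\ge0$ and
$\varphi\in\mathcal K$. By Lemma~\ref{lm:sub}, the set of $\lambda\in B$ for
which some such sum of length $M$ has modulus less than $e^{-C'M}$ has measure
at most
\[
C^2(2\kappa+1)^{dM}e^{-C'M/C}.
\]
This is summable in $M$ when $C'$ is large. So almost every $\lambda\in B$
satisfies the required bound for all large $M$. If $\lambda$ also avoids the
countably many zeros of these sums, a larger constant covers the remaining
$M$. Taking countably many $\kappa$ and $B$ completes the proof.

\begin{thebibliography}{CFMZ}

\bibitem[AY]{AY} J. C. Alexander and J. A. Yorke, Fat baker's
transformations, {\em Ergodic Theory Dynam. Systems} 4 (1984), 1--23.

\bibitem[AGT]{AGT} A. Avila, S. Gou\"ezel and M. Tsujii, Smoothness of
solenoidal attractors, {\em Discrete Contin. Dyn. Syst.} 15 (2006), 21--35.

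\bibitem[CFMZ]{CFMZ} G. Cheng, X. Fang, X. Ma and H. Zhang, Absolute
continuity and sharp $L^r$ thresholds for rational Bernoulli convolutions,
arXiv:2612.33422.

\bibitem[D]{D} B. Derrida, Random-energy model: an exactly solvable model of
disordered systems, {\em Phys. Rev. B} 24 (1981), 2613--2626.

\bibitem[E]{E} P. Erd\H{o}s, On the smoothness properties of a family of
Bernoulli convolutions, {\em Amer. J. Math.} 62 (1940), 180--186.

\bibitem[H]{H} M. Hochman, On self-similar sets with overlaps and inverse
theorems for entropy, {\em Ann. of Math.} 180 (2014), 773--822.

\bibitem[Ho]{Ho} B. Host, Nombres normaux, entropie, translations,
{\em Israel J. Math.} 91 (1995), 419--428.

\bibitem[JR]{JR} T. Jordan and A. Rapaport, Dimension of ergodic measures
projected onto self-similar sets with overlaps, {\em Proc. Lond. Math. Soc.}
122 (2021), 191--206.

\bibitem[Ka]{Ka} J.-P. Kahane, Sur la distribution de certaines s\'eries
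al\'eatoires, {\em M\'em. Soc. Math. France} 25 (1971), 119--122.

\bibitem[KK1]{KK1} S. Kittle and C. Kogler, The exact overlaps conjecture for
self-similar measures on the real line, arXiv:2610.10511.

\bibitem[KK2]{KK2} S. Kittle and C. Kogler, On $L^p$ density of self-similar
measures and Bernoulli convolutions, arXiv:2611.17277.

\bibitem[M]{M} C. McDiarmid, On the method of bounded differences, in
{\em Surveys in Combinatorics 1989}, Cambridge Univ. Press, 148--188.

\bibitem[O]{O} OpenAI, The entropy-rate dimension formula for self-similar
measures on the line, preprint (2026), github.com/openai/math.

\bibitem[PS]{PS} Y. Peres and W. Schlag, Smoothness of projections, Bernoulli
convolutions, and the dimension of exceptions, {\em Duke Math. J.} 102
(2000), 193--251.

\bibitem[PSS]{PSS} Y. Peres, W. Schlag and B. Solomyak, Sixty years of
Bernoulli convolutions, in {\em Fractal Geometry and Stochastics II},
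Birkh\"auser, 2000, 39--65.

\bibitem[PSz]{PSz} G. P\'olya and G. Szeg\H{o}, {\em Problems and Theorems in
Analysis II}, Springer, 1976.

\bibitem[Sh1]{Sh1} P. Shmerkin, On the exceptional set for absolute
continuity of Bernoulli convolutions, {\em Geom. Funct. Anal.} 24 (2014),
946--958.

\bibitem[Sh2]{Sh2} P. Shmerkin, On Furstenberg's intersection conjecture,
self-similar measures, and the $L^q$ norms of convolutions,
{\em Ann. of Math.} 189 (2019), 319--391.

\bibitem[SS1]{SS1} P. Shmerkin and B. Solomyak, Zeros of $\{-1,0,1\}$ power
series and connectedness loci for self-affine sets, {\em Experiment. Math.}
15 (2006), 499--511.

\bibitem[SS2]{SS2} P. Shmerkin and B. Solomyak, Absolute continuity of
self-similar measures, their projections and convolutions,
{\em Trans. Amer. Math. Soc.} 368 (2016), 5125--5151.

\bibitem[So]{So} B. Solomyak, On the random series $\sum\pm\lambda^n$ (an
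Erd\H{o}s problem), {\em Ann. of Math.} 142 (1995), 611--625.

\bibitem[T]{T} M. Tsujii, Fat solenoidal attractors, {\em Nonlinearity} 14
(2001), 1011--1027.

\end{thebibliography}

\end{document}
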